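# The Auslander–Reiten conjecture on stable equivalences for graded algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We work over an algebraically closed field of any characteristic. We prove that two stably equivalent finite-dimensional algebras have the same number of non-projective simple modules if one of them is positively graded. This implies Alperin's weight conjecture for blocks with abelian defect group and Frobenius inertial quotient, including Kiyota's two open cases with defect group $C_3\times C_3$. We also solve the simple-image problem for self-injective algebras, and show that the graded Cartan determinant of any $\mathbb Z$-graded algebra of finite global dimension is constant.

## 1. Introduction

Throughout, $k$ is algebraically closed, algebras and modules are finite-dimensional unless stated otherwise, and equivalences are $k$-linear. Write $n(A)$ for the number of non-projective simple $A$-modules. The Auslander–Reiten conjecture [ARS, Conjecture 5] asserts that
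$$\underline{\operatorname{mod}}\,A\simeq\underline{\operatorname{mod}}\,A'\quad\Longrightarrow\quad n(A)=n(A').$$

### Previous results

Martínez-Villa proved the conjecture for representation-finite algebras [MV85] and reduced it to self-injective algebras [MV90]. It is also known for:

- special biserial algebras [Po, AZ];
- group algebras of $p$-groups [Li96] and triangular algebras [KL];
- Frobenius-finite algebras and principal centralizer matrix algebras [HX, XZ];
- quadratic monomial algebras [CX].

Rouquier [Ro] showed that gradings can be transported along stable equivalences of Morita type between self-injective algebras. He identified the obstacle to using them: the transported grading is not known to be positive.

Koenig and Liu [KL] asked whether all simple-minded systems of an algebra have the same size. Chan, Koenig and Liu [CKL] asked whether every such system over a self-injective algebra is the image of the simple modules under a stable equivalence of Morita type. This is the *simple-image problem*. They answered both questions for representation-finite self-injective algebras; see [CX] for further known cases. Rickard and Rouquier [RR] reconstructed the associated graded algebra of a self-injective algebra from the images of its simple modules.

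### New results

A *grading* means an arbitrary $\mathbb Z$-grading. It is *positive* if $A_{<0}=0$ and $A_0$ is semisimple. Put $Z\langle1\rangle_j=Z_{j-1}$.

Let $A$ be graded and self-injective. Let $S_1,\dots,S_l$ represent the graded simple modules up to shift, with projective covers $Q_i$. Write
$$\operatorname{soc}Q_i\cong S_{\pi(i)}\langle \ell_i\rangle,\qquad \sigma(A)=\sum_i\ell_i .$$
The integer $\sigma(A)$ does not depend on the representatives.

**Theorem A.** *Suppose that either*

*(a) $A$ has a positive grading, or*

*(b) $A$ is self-injective and each non-simple block of $A$ has a grading with $\sigma\ne0$.*

*Then $n(A')=n(A)$ for every algebra $A'$ stably equivalent to $A$. In case (b), every simple-minded system over $A$ has exactly $n(A)$ members.*

Nothing is assumed about $A'$, the equivalence, or the representation type. Case (a) includes every quiver algebra with homogeneous relations. Case (b) includes the trivial extension of every algebra, and every connected self-injective algebra with a non-trivial non-negative grading.

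**Corollary B.** *Let $\operatorname{char}k=p>0$. Let $B$ be a block of a finite group with abelian defect group $D\neq1$, inertial quotient $E$ and Brauer correspondent $b$. Write $l(-)$ for the number of simple modules.*

1. *If $B$ and $b$ are stably equivalent, then $l(B)=l(b)$. That is, Alperin's weight conjecture holds for $B$.*
2. *If $E$ acts freely on $D\setminus\{1\}$, then $l(B)=l(b)$ is the number of conjugacy classes of $E$, and $|\operatorname{Irr}(B)|=l(B)+(|D|-1)/|E|$.*

For $D=C_3\times C_3$ this gives $(|\operatorname{Irr}(B)|,l(B))=(9,8)$ if $E=C_8$, and $(6,5)$ if $E=Q_8$. These cases were left open by Kiyota [Ki] and are listed as open in [BL]. We do not use the classification of finite simple groups.

Theorem A rests on two further results.

**Theorem C.** *Let $\mathcal X$ be a simple-minded system over a self-injective algebra $A$.*

1. *There are a self-injective algebra $B$ and a stable equivalence of Morita type $\underline{\operatorname{mod}}\,B\to\underline{\operatorname{mod}}\,A$ sending the simple $B$-modules bijectively to $\mathcal X$.*
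2. *If $A$ is graded, the members of $\mathcal X$ are gradable. There are then a graded self-injective algebra $B$ and a triangle equivalence $\underline{\operatorname{gr}}\,B\to\underline{\operatorname{gr}}\,A$ that commutes with $\langle1\rangle$ and sends the graded simple modules bijectively to the shifts of the members of $\mathcal X$.*

**Theorem D.** *Let $\Gamma$ be a basic graded algebra of finite global dimension, with a complete set of primitive orthogonal idempotents $e_1,\dots,e_m\in\Gamma_0$. Put*
$$C_\Gamma(q)_{ij}=\sum_{n}\dim(e_i\Gamma_ne_j)\,q^n .$$
*Then $\det C_\Gamma(q)=\pm1$.*

For positive gradings Theorem D is due to Wilson [Wi], and follows by setting $q=0$. For an arbitrary grading the standard argument gives only $\pm q^\kappa$. Proving $\kappa=0$ is what lets us dispense with positivity of the transported grading.

We do not determine the sign in Theorem D, which is the Cartan determinant conjecture. We also do not prove the Auslander–Reiten conjecture for algebras without a suitable grading.

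### Related methods

Brightbill [Br], following Chuang and Rouquier [CR], treats an orthogonal generating set of a stable category as if it were a set of simple modules, with minimal filtrations serving as composition series. The size of the set is fixed in advance there. In §2 we use a form of their filtration lemma, and build an actual module category with these simple objects. In §§3–5 we show that their number is forced.

The trace identity in §3 is an explicit version of the symmetry of iterated traces on a torus [BN, CP] and of the Lefschetz formulas of [Pol]. We prove it directly, and lift it to Witt vectors to obtain equalities of integers in characteristic $p$.

### Conventions

Modules are right modules. We use the basic facts on graded algebras from [GG]: the radical is homogeneous, a graded indecomposable module is indecomposable, and its grading is unique up to shift. Passing to $eAe$ with $e\in A_0$, we may assume that graded algebras are basic, with primitive idempotents in degree $0$.

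## 2. Proof of Theorem C

Let $A$ be self-injective and $\mathcal T=\underline{\operatorname{mod}}\,A$. Let $\mathcal X=\{X_1,\dots,X_r\}$ consist of indecomposable modules with $\dim\underline{\operatorname{Hom}}(X_i,X_j)=\delta_{ij}$.

The zero object has a *filtration of length* $0$. An object $Y$ has a filtration of length $n$ if there is a triangle $X\to Y\to Y'\to X[1]$ with $X\in\mathcal X$, where $Y'$ has a filtration of length $n-1$. We call $\mathcal X$ a *simple-minded system* if every object has a filtration. In that case every nonzero object has nonzero maps from and to members of $\mathcal X$.

The next lemma is a form of [Br, Lemma 3.7] and [CR, Lemma 7.1]; see also [Du].

**Lemma 2.1.** *If $Y$ has a filtration of length $n$ and $f:Y\to X_i$ is nonzero, then the cocone of $f$ has a filtration of length $n-1$. Objects with filtrations are closed under extensions and direct summands.*

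*Proof.* Take a triangle $X\to Y\to Y'$ as above. If $X\to Y\to X_i$ is nonzero, it is invertible, and the cocone of $f$ is isomorphic to $Y'$. Otherwise $f$ factors through a nonzero map $f':Y'\to X_i$. The octahedral axiom gives a triangle $X\to\operatorname{cocone}f\to\operatorname{cocone}f'$, and we use induction.

Closure under extensions follows from the octahedral axiom. Suppose that $Y_1\oplus Y_2$ has a filtration and $Y_1\ne0$. Then some map $f:Y_1\to X_i$ is nonzero, and $\operatorname{cocone}f\oplus Y_2$ has a shorter filtration. By induction $\operatorname{cocone}f$ has a filtration, and hence so does $Y_1$. ∎

The definition in [KL] also allows direct summands and nodes in the generating process. Their systems are finite and contain all nodes [KL, Proposition 2.7]. By Lemma 2.1 they are therefore simple-minded systems in our sense.

For the rest of this section, $\mathcal X$ is a simple-minded system and $A$ is graded.

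**Lemma 2.2.** *Each $X_j$ is gradable. Every object of $\underline{\operatorname{gr}}\,A$ is an iterated extension of objects $X_j\langle n\rangle$.*

*Proof.* For $t\in k^\times$, let $\theta_t$ be the automorphism acting on $A_n$ by $t^n$. Let $X^t$ denote the twist of $X$ by $\theta_t$.

Fix $j$. Apply $\operatorname{Hom}_A(-,X_j^t)$ to a complete projective resolution of $X_i$. The resulting complex has finite-dimensional terms independent of $t$, and differentials that are regular in $t$. Its degree-zero cocycles are $\operatorname{Hom}_A(X_i,X_j^t)$, and its degree-zero cohomology is $\underline{\operatorname{Hom}}(X_i,X_j^t)$.

On an open neighbourhood of $t=1$, the ranks of the two adjacent differentials are at least their ranks at $1$. On this neighbourhood,
$$\dim\underline{\operatorname{Hom}}(X_i,X_j^t)\le\delta_{ij}\quad\text{for all }i.$$
Since $X_j^t$ is nonzero in $\mathcal T$, equality holds. So for $i=j$ both ranks are constant, and the spaces $\operatorname{Hom}_A(X_j,X_j^t)$ form a vector bundle near $1$. A local section through the identity is invertible near $1$. Thus the subgroup $\{t:X_j^t\cong X_j\}$ contains a non-empty open set, and so it is all of $k^\times$.

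Consequently the algebraic group
$$\{(t,\phi)\in k^\times\times GL(X_j):\ \phi(xa)=\phi(x)\theta_t(a)\text{ for all }x,a\}$$
surjects onto $k^\times$. So does a maximal torus. Hence there is a cocharacter $s\mapsto(s^d,\phi_s)$ with $d>0$. Multiplication by $A_n$ raises its weights on $X_j$ by $dn$. Since $X_j$ is indecomposable, all weights are congruent modulo $d$. Translating them and dividing by $d$ gives a grading.

Finally, a stably nonzero graded module has a stably nonzero homogeneous map to some $X_j\langle n\rangle$. By Lemma 2.1, its cocone has a shorter ungraded filtration. Induction finishes the proof. ∎

**Step 1: an abelian category.** Choose graded projective resolutions of the $X_i$. By homotopy transfer [Ke01, LH], the algebra
$$H=\bigoplus_{i,j}\operatorname{Ext}^*_A(X_i,X_j)$$
has a strictly unital minimal $A_\infty$-structure over $k^r$, with a strictly unital quasi-isomorphism to the dg endomorphism algebra of the resolutions. All these maps can be chosen to preserve the internal grading.

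The subspace $E=k^r\oplus H^{>0}$ is an $A_\infty$-subalgebra. Indeed, $m_n$ has degree $2-n$, so it sends $n$ elements of positive cohomological degree into degree at least $2$.

Regard $E$ as an $A_\infty$-category with objects $L_i\langle n\rangle$, and let $\mathcal D$ be the homotopy category of its twisted complexes. We obtain a triangle functor
$$\Phi:\mathcal D\to D^b(\operatorname{gr}A),\qquad L_i\langle n\rangle\mapsto X_i\langle n\rangle,$$
that commutes with $\langle1\rangle$.

The objects $L_i\langle n\rangle$ generate $\mathcal D$. They have no morphisms of negative degree, and their only degree-zero morphisms are scalar multiples of identities. By the standard construction for simple-minded collections [RR, KY], their extension closure $\mathcal H$ is the heart of a bounded t-structure. It is a Hom-finite length category whose simple objects are the $L_i\langle n\rangle$. (One may apply the construction to finite subsets and take the union.) In particular, $\operatorname{Ext}^1_{\mathcal H}(Y,Z)=\operatorname{Hom}_{\mathcal D}(Y,Z[1])$, and $\Phi$ restricts to an exact functor $\mathcal H\to\operatorname{gr}A$.

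**Step 2: comparison of morphisms.** Let $\bar\Phi$ be the composite of $\Phi$ with $D^b(\operatorname{gr}A)\to\underline{\operatorname{gr}}\,A$. For $Y,Z\in\mathcal H$, the map
$$\operatorname{Hom}_{\mathcal D}(Y,Z[j])\longrightarrow\operatorname{Hom}_{\underline{\operatorname{gr}}A}(\bar\Phi Y,\bar\Phi Z[j])\tag{2.1}$$
is surjective for $j=0$ and bijective for $j\ge1$. This holds for simple objects by construction. The general case follows by induction on length, using the four lemmas.

Lemma 2.2 and the case $j=1$ now show that $\bar\Phi:\mathcal H\to\underline{\operatorname{gr}}\,A$ is essentially surjective.

**Step 3: projective objects.** By (2.1), every $Q\in\mathcal H$ with $\bar\Phi Q=0$ is both projective and injective.

Given $Y\in\mathcal H$, choose $Z\in\mathcal H$ and an isomorphism $\bar\Phi Y\to\bar\Phi Z[1]$. Lift it to $\delta:Y\to Z[1]$. In the corresponding exact sequence
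$$0\to Z\to Q\to Y\to0$$
we have $\bar\Phi Q=0$. Dually, $Y$ embeds in an object killed by $\bar\Phi$. So $\mathcal H$ is a Frobenius category, and its projective objects are exactly those killed by $\bar\Phi$.

Suppose $f:W\to Y$ satisfies $\bar\Phi f=0$. Then $\delta f=0$ by (2.1), so $f$ factors through $Q$. Therefore $\Phi$ induces an equivalence $\underline{\mathcal H}\to\underline{\operatorname{gr}}\,A$. It is a triangle equivalence because $\Phi$ is exact and preserves projectives.

Let $Q$ now be a projective cover of $\bigoplus_iL_i$, and put $B=\bigoplus_n\operatorname{Hom}_{\mathcal H}(Q\langle n\rangle,Q)$. This graded algebra is finite-dimensional because $Q$ has finite length. We have $\mathcal H\simeq\operatorname{gr}B$, so $B$ is self-injective. This proves part 2.

Steps 1–3 without the internal grading give an exact functor $\operatorname{mod}B\to\operatorname{mod}A$ that induces a stable equivalence and sends the simple modules to $\mathcal X$. A stable equivalence between self-injective algebras induced by an exact functor is of Morita type [Ri, Theorem 3.2]. This proves part 1. ∎

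## 3. Proof of Theorem D

The simple $\Gamma$-modules have finite graded projective resolutions. Hence $C_\Gamma(q)$ is invertible over $\mathbb Z[q^{\pm1}]$, and $\det C_\Gamma(q)=\pm q^\kappa$ for some integer $\kappa$.

We express $\kappa$ through the error term in a Lefschetz formula for "half" of the $\mathbb Z$-covering of $\Gamma$. We then show that this error term vanishes by computing one trace in two ways.

### 3.1 The covering

Put $I=\{1,\dots,m\}\times\mathbb Z$, and call $h(i,s)=s$ the *height*. Define a non-unital algebra $R=\bigoplus_{x,y\in I}e_xRe_y$ by
$$e_{(i,s)}Re_{(j,t)}=e_i\Gamma_{t-s}e_j .$$
It is the direct sum of $S=\bigoplus_x ke_x$ and a nilpotent ideal. Let $S_{<L}$ be the span of the $e_x$ with $h(x)<L$.

In this section bimodules may be infinite-dimensional, and satisfy $X=\bigoplus e_xXe_y$. Complexes are graded homologically, $|\cdot|$ denotes homological degree, and $\chi$ denotes Euler characteristic. We write $XX'$ for $X\otimes_RX'$, and $X^n$ for the $n$-th tensor power. The *support* of $X$ is $\{h(x):e_xX\ne0\}$.

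A bounded complex $X$ of $R$-bimodules is *banded* if the spaces $e_xXe_y$ are finite-dimensional and vanish whenever $|h(x)-h(y)|$ exceeds some constant. It is *good* if, in addition, its underlying graded bimodule is $R\otimes_SU\otimes_SR$ for a graded $S$-bimodule $U$.

Good complexes are closed under cones and tensor products. They are bounded complexes of projective bimodules. So morphisms out of them in the derived category are homotopy classes of chain maps.

Since $k$ is algebraically closed, $\Gamma$ has a finite graded projective bimodule resolution. Its covering is a good resolution $P\to R$. Every banded bimodule $Z$ has the good resolution $PZP$. Induction using truncation triangles gives:

> $(*)$ A banded complex is quasi-isomorphic to a good complex whose support lies within bounded distance of the support of its homology.

Let $C=(\dim e_xRe_y)_{x,y\in I}$. This banded matrix has a banded inverse, given by the coefficients of $C_\Gamma(q)^{-1}$. For a good complex $X$, put
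$$M(X)=(\chi(e_xUe_y))_{x,y},\qquad [X]=C\,M(X).$$
Then $\chi(e_xXe_y)=([X]C)_{xy}$. So $[X]$ is invariant under quasi-isomorphism and additive on triangles. Also $[P]=1$ and $[XX']=[X][X']$.

Put $X^\natural=X/[R,X]$. For good $X$, put $HH(X)=H_*(X^\natural)$; in this case $X^\natural=\bigoplus_{x,y}e_xUe_y\otimes e_yRe_x$. If $X$ has finite-dimensional homology, then by $(*)$ we may take $U$ finite-dimensional, and we obtain
$$\chi(HH(X))=\operatorname{tr}[X].\tag{3.1}$$

**Lemma 3.1.** *We have $R^\natural=S$, and $P^\natural\to R^\natural$ is a quasi-isomorphism.*

*Proof.* We repeat Keller's argument [Ke98, §2]. The homology of $P^\natural$ is the Hochschild homology $HH_*(R)$ of the category $\operatorname{proj}R$ of finitely generated projective modules. The resolution $P\to R$ gives an exact sequence of endofunctors of this category. Maps induced on Hochschild homology are additive on such sequences [McC, Ke98]. So
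$$\mathrm{id}=\sum_n(-1)^n(-\otimes_RP_n)_* .$$
Each functor $-\otimes_RP_n$ factors through $-\otimes_SR:\operatorname{proj}S\to\operatorname{proj}R$. Hence $S=HH_*(S)\to HH_*(R)$ is surjective. It is injective because $S$ is an algebra retract of $R$. ∎

### 3.2 Cutoffs

A *cutoff* is a good complex $X$ in non-negative degrees, together with a chain map $f:X\to R$, such that:

- $e_xX=0$ for $h(x)\ll0$;
- $e_xX\to e_xR$ is a quasi-isomorphism for $h(x)\gg0$.

The image of $f_*:HH(X)\to S$ contains every $e_x$ of sufficiently large height, and involves only heights that are bounded below.

By $(*)$ there is a triangle
$$Y\xrightarrow{\ \iota\ }X\xrightarrow{\ f\ }R\to Y[1]\tag{3.2}$$
in which $Y$ is good, with support bounded above, and $\iota$ is a chain map. The image of $\iota$ has bounded support, so it is finite-dimensional. By Lemma 3.1, $\ker f_*=\operatorname{im}\iota_*$. Thus
$$K_L(X)=f_*^{-1}(S_{<L})$$
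is finite-dimensional, and $\chi(K_L(X))-mL$ is independent of $L$ for $L\gg0$.

Let $\Pi$ be the diagonal matrix projecting onto heights $\ge0$. Since $\chi(e_xXe_y)=([X]C)_{xy}$, the matrix $[X]-\Pi$ has finitely many nonzero entries. Define
$$\varepsilon(X)=\chi(K_L(X))-mL-\operatorname{tr}([X]-\Pi)\qquad(L\gg0).$$

**Lemma 3.2.** *There is a cutoff $F$ with $[F]=\Pi$. The integer $\varepsilon(X)$ is the same for all cutoffs.*

*Proof.* Choose $\rho$ such that $e_xRe_y=0$ for $|h(x)-h(y)|>\rho$. In $P_n$, keep the summands $Re_x\otimes e_yR$ with $h(x)\ge n\rho$. They form a subcomplex $F'$, which is a cutoff.

The matrix $M(F')-C^{-1}\Pi$ has finitely many nonzero entries. Correct these by adding finitely many summands $Re_x\otimes e_yR$ in degrees $0$ and $1$, with zero differential and zero map to $R$. This gives $F$.

Now let $X\to X'$ be a chain map of cutoffs over $R$. Its cone $Z$ has finite-dimensional homology. For large $L$, the kernel of the surjection $X^\natural\to S/S_{<L}$ has homology $K_L(X)$, and likewise for $X'$. Hence, by (3.1),
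$$\chi(K_L(X'))-\chi(K_L(X))=\chi(HH(Z))=\operatorname{tr}([X']-[X]).$$
So $\varepsilon(X)=\varepsilon(X')$. Finally, for any two cutoffs $X$ and $X'$, the product $XX'$ is a cutoff that maps to both. ∎

Write $\varepsilon(\Gamma)$ for this integer. Give $\Gamma^{\rm op}$ the negated grading, so that its covering is $R^{\rm op}$ with the same heights.

**Lemma 3.3.** $\kappa=\varepsilon(\Gamma^{\rm op})-\varepsilon(\Gamma)$.

*Proof.* The complex $F$ is also a cutoff for $R^{\rm op}$, with the same $K_L(F)$. Over $R^{\rm op}$, the matrix $[F]$ is replaced by the transpose of $M(F)C=C^{-1}\Pi C$. Thus
$$\varepsilon(\Gamma^{\rm op})-\varepsilon(\Gamma)=\operatorname{tr}\big(C^{-1}(C\Pi-\Pi C)\big)=\sum_{x,y}(C^{-1})_{yx}C_{xy}(\Pi_{yy}-\Pi_{xx}).$$
For $x=(i,s)$ and $y=(j,s+n)$, the sum of $\Pi_{yy}-\Pi_{xx}$ over all $s$ is $n$. So the right side is the constant term of
$$\operatorname{tr}\Big(C_\Gamma(q)^{-1}\,q\tfrac{d}{dq}C_\Gamma(q)\Big).$$
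By Jacobi's formula this expression equals $\kappa$. ∎

It therefore suffices to prove that $\varepsilon(\Gamma)=0$ for every $\Gamma$.

### 3.3 Two operators

If $\operatorname{char}k=p>0$, fix a power $N$ of $p$. If $\operatorname{char}k=0$, put $N=1$.

Fix $f:F\to R$ as in Lemma 3.2. The same construction with heights reversed gives a good complex that maps to $R$, resolves $R$ at low heights, vanishes at high heights, and has matrix $1-\Pi$. Translate it by $L$ and call the result $g:G\to R$. Then $[G]=\Pi_{<L}$, the projection onto heights $<L$.

We take $L$ sufficiently large in terms of $N$ and the untranslated data. Write
$$F=R\otimes_SU\otimes_SR,\qquad G=R\otimes_SV\otimes_SR .$$
The space $U\otimes_SR\otimes_SV$ is finite-dimensional.

Let $Z$ be a product of $n$ copies of $F$ and $n$ copies of $G$, in any order, where $1\le n\le N$. Applying $g$ to every factor $G$ gives $\pi_F:Z\to F^n$. Similarly we have $\pi_G:Z\to G^n$. We claim that the total complex of
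$$Z\xrightarrow{(\pi_F,\pi_G)}F^n\oplus G^n\xrightarrow{(f^{\otimes n},\,-g^{\otimes n})}R\tag{3.3}$$
is acyclic.

To check this, multiply on the left by $e_x$. For each initial subproduct $Z'$ of $Z$ or of $G^n$, the complex $e_xZ'$ is built from modules $e_yR$ with $|h(y)-h(x)|$ bounded independently of $L$. If $h(x)\le L/2$, then $e_y\operatorname{cone}(g)$ is contractible for all these $y$. Hence $e_x\pi_F$ and $e_xg^{\otimes n}$ are quasi-isomorphisms. If $h(x)\ge L/2$, the same argument applies to $e_x\pi_G$ and $e_xf^{\otimes n}$. This proves the claim.

In particular, $FG$ and $GF$ are both homotopy pullbacks of $F\to R\leftarrow G$. So there is a chain map $c:FG\to GF$ with homotopies
$$(g\otimes1)c\simeq1\otimes g,\qquad(1\otimes f)c\simeq f\otimes1.\tag{3.4}$$
Let $c_N:F^NG\to GF^N$ move $G$ to the left by $N$ applications of $c$. Induction gives
$$(g\otimes1)c_N\simeq1\otimes g,\qquad(1\otimes f^{\otimes N})c_N\simeq f^{\otimes N}\otimes1.\tag{3.5}$$

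**The first operator.** Let $G^\vee=\bigoplus_x\operatorname{Hom}_R(e_xG,R)$ be the dual of $G$ as a complex of right modules. There are coevaluation and evaluation maps $R\to GG^\vee$ and $G^\vee G\to R$. For a chain map $\phi:XG\to GX'$, define the chain map
$$\operatorname{Tr}\phi:\ X^\natural\to(XGG^\vee)^\natural\xrightarrow{\phi}(GX'G^\vee)^\natural\cong(X'G^\vee G)^\natural\to X'^\natural .$$

For an explicit formula, choose a homogeneous basis $\{w\}$ of $R\otimes_SV$ compatible with the idempotents. For homogeneous $z\in e_xXe_x$, write $\phi(z\otimes w)=\sum_{w'}w'\otimes\phi_{w'w}(z)$. Then
$$(\operatorname{Tr}\phi)(z)=\sum_w(-1)^{|w|(|z|+1)}\phi_{ww}(z).\tag{3.6}$$
This construction has the following properties.

1. It preserves homotopies and is natural in $X$ and $X'$.
2. For a chain map $\psi:X\to GX'$, we have $\operatorname{Tr}(\psi\circ(1\otimes g))=((g\otimes1)\psi)^\natural$.
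3. For $X=X'=R$, the map $\operatorname{Tr}(\mathrm{id}_G)$ sends $e_x$ to $\sum_y[G]_{xy}e_y$. So it is the projection $\Pi_{<L}$ of $S$.

Property 1 follows from the definition, and property 3 from (3.6). For property 2, write $\psi(z)=\sum_w w\otimes\psi_w(z)$. The two sides are $\sum_w\psi_w(z)g(w)$ and $\sum_wg(w)\psi_w(z)$, which agree modulo commutators. No signs occur, since $g(w)=0$ unless $|w|=0$.

Define $T_1=\operatorname{Tr}(c_N)$, an endomorphism of $(F^N)^\natural$.

**Lemma 3.4.** *On homology, $T_1$ has no eigenvalues other than $0$ and $1$. Its generalized $1$-eigenspace has Euler characteristic $mL+\varepsilon(\Gamma)$.*

*Proof.* Put $X=F^N$, and let $f_*:HH(X)\to S$ be induced by $f^{\otimes N}$. By (3.5) and properties 1 and 3,
$$f_*T_1=\Pi_{<L}f_* .$$

Take $\iota:Y\to X$ as in (3.2). It is independent of $L$, and the support of $Y$ is bounded above. So for large $L$, the map $1\otimes g:YG\to Y$ is a quasi-isomorphism of good complexes, and hence a homotopy equivalence. Therefore
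$$c_N(\iota\otimes1)\simeq\psi\circ(1\otimes g)$$
for some $\psi:Y\to GX$. Composing with $g\otimes1$ and using (3.5) gives $(g\otimes1)\psi\simeq\iota$. Properties 1 and 2 now give $T_1\iota_*=\iota_*$.

Thus $T_1$ is the identity on $\ker f_*$, and it induces the projection $\Pi_{<L}$ on $\operatorname{im}f_*$. Its generalized $1$-eigenspace therefore has Euler characteristic $\chi(K_L(X))$. Since $[X]=\Pi^N=\Pi$, this equals $mL+\varepsilon(\Gamma)$. ∎

**The second operator.** Define
$$T_2:\ ((FG)^N)^\natural\xrightarrow{\ c^{\otimes N}\ }((GF)^N)^\natural\xrightarrow{\ \sim\ }((FG)^N)^\natural,$$
where the last map moves the first factor $G$ to the end, with the Koszul sign.

**Lemma 3.5.** *The operator $T_2$ is unipotent on $HH((FG)^N)$, and this space has Euler characteristic $mL$.*

*Proof.* By (3.1), the Euler characteristic is $\operatorname{tr}((\Pi\,\Pi_{<L})^N)=mL$.

For large $L$, the map $HH(F^N)\oplus HH(G^N)\to S$ is surjective. Lemma 3.1 and the long exact sequence of (3.3) therefore show that
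$$(\pi_F,\pi_G)_*:HH((FG)^N)\to HH(F^N)\oplus HH(G^N)$$
is injective.

By (3.4), this injection intertwines $T_2$ with the identity on the first summand and the cyclic rotation on the second. So $T_2^N=1$ on homology. By the choice of $N$, this says $(T_2-1)^N=0$. ∎

### 3.4 The torus identity

Let $\mathcal O$ be the ring of Witt vectors $W(k)$ in positive characteristic, and $\mathcal O=k$ in characteristic zero. Write $\operatorname{str}$ for the alternating sum of traces.

**Lemma 3.6.** *In suitable bases, $T_1$ and $T_2$ have degree-preserving lifts $\widetilde T_1,\widetilde T_2$ over $\mathcal O$, each with finitely many nonzero entries, such that*
$$\operatorname{str}\widetilde T_1^{\,N}=\operatorname{str}\widetilde T_2^{\,N}.$$

The differentials are not lifted, and the lifted multiplication below need not be associative.

*Proof.* Choose homogeneous bases of all the spaces $e_xRe_y$, $e_xUe_y$ and $e_xVe_y$. Call their elements *letters from $x$ to $y$*. We use $u$ for letters of $U$, $v$ for letters of $V$, and $a,b,d,\beta,\gamma,\delta$ for letters of $R$. Define structure constants by
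$$ab=\sum_\gamma\mu^\gamma_{a,b}\,\gamma,\qquad c(u\otimes\gamma\otimes v)=\sum t^{\,a,v',b,u',d}_{\,u,\gamma,v}\ a\otimes v'\otimes b\otimes u'\otimes d .$$
Set them to zero unless the input and output words are composable and have the same endpoints. Only finitely many constants $t$ are nonzero. Subscripts below are read modulo $N$.

*The matrix of $T_1$.* A basis of $(F^N)^\natural$ consists of the closed words $u_1\delta_1\cdots u_N\delta_N$. Represent such a word by $\delta_Nu_1\delta_1\cdots u_N$, and append $w=\gamma_Nv_N$.

For $i=N,\dots,1$, apply $c$ to $u_i\gamma_iv_i$, producing $a_iv_{i-1}b_iu_i'd_i$. Then expand $\delta_{i-1}a_i$ in letters $\gamma_{i-1}$. Taking the trace imposes $\gamma_0v_0=\gamma_Nv_N$ and leaves $u_1'(d_1b_2)\cdots u_N'(d_Nb_1)$.

By (3.6), the coefficient of $u_1'\delta_1'\cdots u_N'\delta_N'$ is
$$\sum_{a,b,d,\gamma,v}(-1)^{|v_N|(\xi+1)}\prod_i t^{\,a_i,v_{i-1},b_i,u_i',d_i}_{\,u_i,\gamma_i,v_i}\ \mu^{\gamma_i}_{\delta_i,a_{i+1}}\ \mu^{\delta_i'}_{d_i,b_{i+1}},\tag{3.7}$$
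where $\xi=\sum_i|u_i|$.

*The matrix of $T_2$.* A basis of $((FG)^N)^\natural$ consists of the closed words $\prod_iu_i\gamma_iv_i\beta_i$. The map $c^{\otimes N}$ replaces each $u_i\gamma_iv_i$ by $a_iv_{i-1}'\beta_{i-1}'u_i'd_i$. The rotation moves $v_0'=v_N'$ to the end. Between $u_i'$ and $v_i'$ stands the product $(d_i\beta_i)a_{i+1}$.

So the coefficient of $\prod_iu_i'\gamma_i'v_i'\beta_i'$ is
$$\sum_{a,d,\delta}(-1)^{|v_N'|(\zeta+1)}\prod_i t^{\,a_i,v_{i-1}',\beta_{i-1}',u_i',d_i}_{\,u_i,\gamma_i,v_i}\ \mu^{\delta_i}_{d_i,\beta_i}\ \mu^{\gamma_i'}_{\delta_i,a_{i+1}},\tag{3.8}$$
where $\zeta=\sum_i(|u_i|+|v_i|)$.

*The lifts.* Lift every constant $\mu$ and $t$ to $\mathcal O$, lifting zero to zero. Define $\widetilde T_1$ and $\widetilde T_2$ by (3.7) and (3.8), using the lifted constants. Both matrices have finitely many nonzero entries.

A *labelling* assigns letters $u_{ij},v_{ij},a_{ij},b_{ij},d_{ij},\gamma_{ij},\delta_{ij}$ to each $(i,j)\in(\mathbb Z/N)^2$. Its *weight* is
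$$\prod_{i,j}t^{\,a_{ij},\,v_{i-1,j},\,b_{ij},\,u_{i,j+1},\,d_{ij}}_{\,u_{ij},\,\gamma_{ij},\,v_{ij}}\ \ \mu^{\gamma_{ij}}_{\delta_{ij},\,a_{i+1,j}}\ \ \mu^{\delta_{i,j+1}}_{d_{ij},\,b_{i+1,j}} .$$
Both supertraces are signed sums of these weights over all labellings:

- To expand $\operatorname{str}\widetilde T_1^N$, name the input at step $j$ as $\prod_iu_{ij}\delta_{ij}$. Give the summation variables in (3.7) the second index $j$.
- To expand $\operatorname{str}\widetilde T_2^N$, name the input at step $s$ as $\prod_iu_{ij}\gamma_{ij}v_{ij}b_{i+1,j}$, where $j=i+s$. Name the summation variables $a_i,d_i,\delta_i$ in (3.8) as $a_{ij},d_{ij},\delta_{i,j+1}$.

In a labelling of nonzero weight, all these input words are closed, because nonzero structure constants preserve endpoints.

*The signs.* Since $c$ has degree zero, a labelling of nonzero weight satisfies
$$|u_{ij}|+|v_{ij}|=|u_{i,j+1}|+|v_{i-1,j}|.\tag{3.9}$$
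So the input words in the first expansion all have degree $\xi=\sum_i|u_{i1}|$. Those in the second all have degree $\zeta=\sum_i(|u_{ii}|+|v_{ii}|)$. Put $\eta=\sum_j|v_{Nj}|$. The signs of the labelling in the two expansions are
$$(-1)^{\xi+\eta(\xi+1)}\qquad\text{and}\qquad(-1)^{\zeta+\eta(\zeta+1)} .$$
Summing (3.9) over $1\le j<i\le N$ gives $\zeta=\xi+\eta$. The exponents therefore differ by the even number $\eta+\eta^2$, and the signs agree. ∎

### 3.5 End of the proof

Each $T_i$ has finite rank. So its complex is a direct sum of generalized eigenspaces, and those with eigenvalue $\lambda\ne0$ are finite-dimensional. Their Euler characteristics can be computed on homology.

By Lemmas 3.4 and 3.5, these Euler characteristics vanish for $\lambda\ne0,1$. For $\lambda=1$ they are $mL+\varepsilon(\Gamma)$ for $T_1$, and $mL$ for $T_2$. In characteristic zero, Lemma 3.6 now gives $\varepsilon(\Gamma)=0$.

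In characteristic $p$ we use a standard congruence. For a finite square matrix $T$ over $\mathcal O$, the residue of $\operatorname{tr}T^N$ modulo $pN$ depends only on the characteristic polynomial of $T$ modulo $p$. To see this, write
$$\det(1-zT)=\prod_{d\ge1}(1-w_dz^d).$$
Taking logarithmic derivatives gives $\operatorname{tr}T^N=\sum_{d\mid N}d\,w_d^{N/d}$. Since $N$ is a power of $p$, each summand is determined modulo $pN$ by the residue of $w_d$ modulo $p$.

We may therefore replace $\widetilde T_i$, in each degree, by a diagonal matrix of fixed lifts of the eigenvalues of $T_i$, with $0$ and $1$ lifted to themselves. This gives
$$mL+\varepsilon(\Gamma)\equiv\operatorname{str}\widetilde T_1^N=\operatorname{str}\widetilde T_2^N\equiv mL\pmod{pN}.$$
The integer $\varepsilon(\Gamma)$ is thus divisible by every power of $p$, so it is zero.

The same holds for $\Gamma^{\rm op}$, and Lemma 3.3 gives $\kappa=0$. ∎

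## 4. The integer $\sigma$ is a stable invariant

Let $A$ be graded and self-injective. Write $D=\operatorname{Hom}_k(-,k)$ and $\nu=D\operatorname{Hom}_A(-,A)$, with their natural gradings. In $\underline{\operatorname{gr}}\,A$, the Auslander–Reiten translate is $\tau=\Omega^2\nu$, and the Serre functor is $\Omega\nu$. So triangle equivalences between graded stable categories commute with $\tau$ and $\nu$.

**Proposition 4.1.** *Let $A$ and $B$ be graded self-injective algebras. If there is a triangle equivalence $\underline{\operatorname{gr}}\,B\simeq\underline{\operatorname{gr}}\,A$ commuting with $\langle1\rangle$, then $\sigma(A)=\sigma(B)$.*

*Proof.* Let $Y_1,\dots,Y_s$ be non-projective indecomposable graded $A$-modules, pairwise non-isomorphic up to shift. Put
$$M=A\oplus\bigoplus_jY_j,\qquad\Gamma=\operatorname{End}_A(M),\qquad H=\operatorname{Hom}_A(M,-).$$
Let $\mathcal Y\subset\underline{\operatorname{gr}}\,A$ be the additive closure of the objects $Y_j\langle n\rangle$.

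A *finite $\mathcal Y$-resolution* of $Z$ is a sequence of triangles
$$Z_{n+1}\to W_n\to Z_n\to Z_{n+1}[1]$$
in which $Z_0=Z$, each $W_n\to Z_n$ is a right $\mathcal Y$-approximation, and $Z_n=0$ for large $n$.

**Step 1.** *The algebra $\Gamma$ has finite global dimension if and only if every object has a finite $\mathcal Y$-resolution.*

Adding a projective cover of $Z_n$ to $W_n$ realizes each triangle by a short exact sequence that remains exact under $H$. So a finite $\mathcal Y$-resolution of $Z$ gives a finite graded projective resolution of $H(Z)$.

Conversely, a finite graded projective resolution of $H(Z)$ is obtained by applying $H$ to an exact sequence of graded modules. That sequence breaks into triangles of the above form.

Finally, each graded simple $\Gamma$-module has a second syzygy of the form $H(Z)$. This proves Step 1.

Assume from now on that these conditions hold. Let $q$ act on Grothendieck groups by $\langle1\rangle$. Then $K=K_0(\operatorname{gr}\Gamma)$ is free over $\mathbb Z[q^{\pm1}]$ on the classes of the $H(Q_i)$ and the $H(Y_j)$. Let $K'$ be the span of the classes $[H(Q_i)]$.

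Identify $K/K'$ with the free module on symbols $[Y_j]$. By Step 1, the class of $H(Z)$ in $K/K'$ is
$$\operatorname{ind}Z=\sum_n(-1)^n[W_n]$$
for any finite $\mathcal Y$-resolution of $Z$. Define an endomorphism $\Theta$ of $K/K'$ by $\Theta[Y_j]=\operatorname{ind}(\tau Y_j)$.

**Step 2.** *We have $\det\Theta=\pm q^{\sigma(A)}$.*

Let $\Psi$ be the linear endomorphism of $K$ that sends $[H(W)]$ to $[D\operatorname{Hom}_A(W,M)]$, for each indecomposable summand $W$ of $M$. In the basis of simple modules, these projective and injective classes have matrices $C_\Gamma(q)$ and $C_\Gamma(q^{-1})^{\mathsf T}$. By Theorem D,
$$\det\Psi=\frac{\det C_\Gamma(q^{-1})}{\det C_\Gamma(q)}=1 .$$

For a projective module $Q$, we have $D\operatorname{Hom}_A(Q,M)=H(\nu Q)$. Comparing socles gives $\nu Q_{\pi(i)}\cong Q_i\langle-\ell_i\rangle$. So $\Psi$ preserves $K'$, and its determinant there is $\pm q^{-\sigma(A)}$.

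A minimal graded projective presentation $Q^1\to Q^0\to Y_j\to0$ gives an exact sequence
$$0\to H(\tau Y_j)\to H(\nu Q^1)\to H(\nu Q^0)\to D\operatorname{Hom}_A(Y_j,M)\to0 .$$
Hence $\Psi$ induces $\Theta$ on $K/K'$. This proves Step 2.

**Step 3.** Take for the $Y_j$ the non-projective indecomposable summands of the modules $A/\operatorname{rad}^iA$, up to shift. Then $\Gamma$ has finite global dimension by Auslander's theorem [Au].

Transport the $Y_j$ to $\underline{\operatorname{gr}}\,B$. The equivalence preserves finite resolutions, so by Step 1 the corresponding endomorphism algebra over $B$ also has finite global dimension. The equivalence preserves $\tau$ and $\operatorname{ind}$, so the two matrices $\Theta$ agree. Step 2 gives $\sigma(A)=\sigma(B)$. ∎

## 5. Proofs of Theorem A and Corollary B

### Theorem A(b)

The non-projective simple modules of any algebra form a simple-minded system in the sense of [KL], and every stable equivalence preserves such systems [KL, Lemma 2.3 and Theorem 3.2]. So it suffices to show that each simple-minded system $\mathcal X=\{X_1,\dots,X_r\}$ over $A$ has $r=n(A)$.

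Such a system decomposes along the blocks of $A$. We may therefore assume that $A$ is connected, non-simple and graded, with $\sigma(A)\ne0$.

Take $B$ from Theorem C(2). It has $r$ simple modules $L_1,\dots,L_r$, and $\sigma(B)=\sigma(A)$ by Proposition 4.1.

Choose $t>0$ divisible by the orders of the Nakayama permutations of $A$ and $B$. Since $\nu^{-1}S_i\cong S_{\pi(i)}\langle\ell_i\rangle$, there are integers $d_i$ and $d_j'$ with
$$\nu^{-t}S_i\cong S_i\langle d_i\rangle,\qquad\nu^{-t}L_j\cong L_j\langle d_j'\rangle,$$
and
$$\sum_id_i=t\,\sigma(A),\qquad\sum_jd_j'=t\,\sigma(B).$$

Applying $\nu^{-t}$ shows that the finite-dimensional graded space $\operatorname{Ext}^1_A(S_i,S_j)$ is isomorphic to its shift by $d_i-d_j$. So $d_i=d_j$ whenever this space is nonzero. Since $A$ is connected, all the $d_i$ have a common value $d$. Moreover $d\neq0$, because $\sigma(A)\ne0$.

The equivalence commutes with $\nu$, so $\nu^{-t}X_j\cong X_j\langle d_j'\rangle$ in the stable category. Both sides are indecomposable and non-projective, so they are isomorphic as graded modules. Comparing graded composition factors gives $d_j'=d$. Hence
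$$r\,d=t\,\sigma(B)=t\,\sigma(A)=n(A)\,d,$$
and $r=n(A)$. ∎

We record why (b) covers the examples in the introduction. Suppose that $A$ is self-injective and non-negatively graded, with $A\neq A_0$. The highest-degree part of $e_iA$ is a submodule, so it contains the simple socle. Thus all $\ell_i\ge0$ and some $\ell_i>0$, which gives $\sigma(A)>0$. For a trivial extension $\Lambda\ltimes D\Lambda$, put $D\Lambda$ in degree $1$.

### Theorem A(a)

We use two results of Martínez-Villa; see also [XZ] and [CX, §2].

**Node deletion** [MV80, Theorem 2.10]. A *node* of a bound quiver algebra is a vertex, neither a source nor a sink, through which all paths of length two vanish. Splitting each node into a source and a sink, and keeping the remaining relations, gives a stably equivalent algebra without nodes.

Each splitting adds one simple projective module, so $n(A)$ is unchanged. The radical and its multiplication are also unchanged, so a positive grading is inherited.

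**Reduction to the Frobenius part** [MV90, §§1–2]. The *Frobenius part* of $A$ is the self-injective algebra $\Delta_A=eAe$, where $e$ is the sum of the $e_i$ for which $\nu^j(e_iA)$ is projective for all $j\ge0$. If $A$ and $A'$ are stably equivalent and have no nodes or simple blocks, then $\Delta_A$ and $\Delta_{A'}$ are stably equivalent. If moreover $n(\Delta_A)=n(\Delta_{A'})$, then $n(A)=n(A')$.

Now let $A$ be positively graded and stably equivalent to $A'$. Delete the nodes and simple blocks of both algebras. Then $\Delta_A=eAe$ is positively graded and self-injective. None of its non-simple blocks is concentrated in degree $0$, so each has $\sigma>0$. Part (b) gives $n(\Delta_A)=n(\Delta_{A'})$, and hence $n(A)=n(A')$. ∎

### Corollary B

By Külshammer's theorem [Kü], $b$ is Morita equivalent to a twisted group algebra $k_\alpha(D\rtimes E)$, with $\alpha$ inflated from the $p'$-group $E$. We recall why this algebra is positively graded (compare [Ro]).

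Decompose $D$ into $E$-stable homocyclic factors. For a factor $D'$ of exponent $p^a$, choose an $E$-stable complement $V$ to $\operatorname{rad}^2kD'$ in $\operatorname{rad}kD'$. The natural $E$-equivariant surjection
$$\operatorname{Sym}(V)/(v^{p^a}:v\in V)\longrightarrow kD'$$
is an isomorphism, by comparing dimensions. Put each $V$ in degree $1$ and the semisimple algebra $k_\alpha E$ in degree $0$. Part 1 now follows from Theorem A.

Suppose that $E$ acts freely on $D\setminus\{1\}$. By Puig's theorem ([Pu, 6.8]; [Li18, Theorem 10.5.1]), both $B$ and $b$ are stably equivalent of Morita type to $k(D\rtimes E)$. When $E=1$, this is the structure theorem for nilpotent blocks. Theorem A gives $l(B)=l(b)=l(k(D\rtimes E))$, which is the number of conjugacy classes of $E$.

Finally, Brauer's formula gives $|\operatorname{Irr}(B)|=\sum_ul(b_u)$. Here $u$ runs through representatives of the $E$-orbits on $D$, and $b_u$ is the associated block of the centralizer of $u$. For $u\ne1$, this block has abelian defect group and trivial inertial quotient, so $l(b_u)=1$. There are $(|D|-1)/|E|$ such orbits. ∎
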